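# Lawson's theorem in every dimension: minimal embeddings of $\#_k(S^1\times S^{n-1})$ in $\mathbb S^{n+1}$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Lawson [L] proved that every closed orientable surface $\#_k(S^1\times S^1)$ embeds minimally in the round $\mathbb S^3$. In 1993 Hsiang [H, Problem 6] asked whether $\mathbb S^{n+1}$ contains embedded minimal hypersurfaces diffeomorphic to arbitrary connected sums of products of spheres. The direct analogue of Lawson's theorem concerns $\#_k(S^1\times S^{n-1})$. The equator and a Clifford hypersurface give $k=0,1$. For $n\ge3$ and $k\ge2$, the best results I know are these.

* Kapouleas and Zou [KZ] realized $n=3$, $k=m^2-1$, for large $m$. They also mention an announced construction, by Kapouleas, of doublings of the equator in higher dimensions.
* Ko [Ko], carrying out a proposal of Pitts and Rubinstein, treated $3\le n\le6$. For large $g$ he obtained $k=2g$ when $n=4,5$, and an undetermined $k\in\{2g,2g+2\}$ when $n=3,6$. As he explains, his min-max procedure may increase the first Betti number, which prevents exact control for small $g$.

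Other topological types are constructed in [FT, LW, Wa, Z]. We settle Hsiang's problem for the summand $S^1\times S^{n-1}$, with no restriction on the dimension or on the number of summands.

**Theorem 1.** *For every $n\ge3$ and $k\ge2$ there is a smooth closed embedded minimal hypersurface $M_k\subset\mathbb S^{n+1}$ diffeomorphic to $\#_k(S^1\times S^{n-1})$. It is invariant under $\mathbb Z_2^2\times O(n-1)$. Moreover $|M_k|<2|\mathbb S^n|$, and $|M_k|\to2|\mathbb S^n|$ as $k\to\infty$.*

In particular, every $\mathbb S^{n+1}$ with $n\ge 3$ contains infinitely many diffeomorphism types of embedded minimal hypersurfaces of volume below $2|\mathbb S^n|$. We do not treat summands $S^p\times S^q$ with $p,q\ge2$.

**Method.** Ketover [K] joins a sweepout to its reverse through stabilized surfaces, parametrized by a triangle $t_1\le t_2$. He keeps the area below twice that of a known minimal surface, using [KMN], in order to exclude multiplicity. The flip then forces a minimal surface of the stabilized genus.

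We iterate this flip. Our family is parametrized by a simplex $0\le t_1\le\dots\le t_N\le\pi$, where $N=k+1$. Its faces $t_1=0$ and $t_N=\pi$ carry the configurations of the previous stage with opposite signs, and all its volumes are below $2|\mathbb S^n|$.

Simon–Smith genus bounds are not available here, and two devices replace them. A double monotonicity condition gives regularity in all dimensions and reduces the topology to a count of sign changes. Movable penalties, called pins, control that count. We use the Allen–Cahn approximation, as in [G]. For related arguments that filter surfaces by genus, see [CLW].

## 2. Setting and tools

Fix $n\ge3$. Write points of $\mathbb R^{n+2}$ as $(x,w)$, with $x\in\mathbb R^2$ and $w=(w_1,w')\in\mathbb R\times\mathbb R^{n-1}$. Let $\mathbf e_1,\mathbf e_2$ be the standard basis of the $x$-plane. The group $G$ is generated by the sign changes of $x_1,x_2$ and by $O(n-1)$ acting on $w'$.

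Let $\mathcal C$ be the circle $\{w=0\}$ and put $Y=\mathbb S^{n+1}\setminus\mathcal C$. On $Y$ use the coordinates
$$z=x/|w|\in\mathbb R^2,\qquad \omega=w/|w|\in\mathbb S^{n-1},\qquad s=\arccos\omega_1\in[0,\pi].$$
We denote $O(n-1)$-orbits by $(z,s)$. The *mirrors* are $H^+=\{z_2=0\}$ and $H^-=\{z_1=0\}$. Their intersection is the *edge*.

A $G$-invariant function is *increasing* if, for fixed $s$, it is nondecreasing in $|z_1|$ and nonincreasing in $|z_2|$. A set is increasing if its indicator function is, and *decreasing* if its complement is increasing. Exchanging $z_1$ and $z_2$ exchanges the roles of $+$ and $-$ in everything below.

Put $\rho=|w|=(1+|z|^2)^{-1/2}$. The metric $g=\rho^{-2}g_{\rm round}$ makes $Y$ isometric to $\mathbb H^2\times\mathbb S^{n-1}$, and round area is $g$-area weighted by $\rho^n$. Let
$$dm=\tfrac34\rho^n\,d{\rm vol}_g=\tfrac34\rho^{n+1}dz\,d\omega,\qquad e_\varepsilon(u)=\frac\varepsilon2|\nabla u|_g^2+\frac{(1-u^2)^2}{2\varepsilon}.$$
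The measure $m$ is finite. Its weighted Laplacian is
$$L=(\delta_{ij}+z_iz_j)\partial_i\partial_j+(2-n)z_i\partial_i+\Delta_\omega .$$
It has bounded drift, and we use it because
$$\partial_iL=(L+2z_j\partial_j+2-n)\,\partial_i. \tag{1}$$

Masses and stationarity of varifolds always refer to the round metric. An integral varifold *bounds* a set $K$ if its multiplicity is odd exactly on the reduced boundary of $K$, up to null sets. We pass to subsequences freely. Besides Allard's theorems [A], we use the following results.

**(T1)** [HT]. Let $|u_j|\le1$ solve $\varepsilon_j^2Lu+2u(1-u^2)=0$ in an open set, with bounded energy and $\varepsilon_j\to0$. Then
$$u_j\to2\cdot1_K-1\ \text{ in }L^1_{\rm loc},\qquad e_{\varepsilon_j}(u_j)\,m\to\|V\|,\qquad \varepsilon_j\nabla u_j\otimes\nabla u_j\,m\to\nu\otimes\nu\,\|V\|,$$
where $V$ is a stationary integral varifold bounding $K$ and $\nu$ is its $g$-unit normal. The complement of $\operatorname{spt}V$ is the open set on which $|u_j|\to1$ locally uniformly. By the maximum principle, this convergence is exponentially fast in $1/\varepsilon_j$.

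**(T2)** [TW]. If the $u_j$ are stable, then $\operatorname{spt}V$ is a smooth embedded stable minimal hypersurface outside a set of codimension at least $7$.

The Riemannian versions of (T1) and (T2) are in [G]. We apply them to $Y\times S^1$ with the metric $g+\rho^{2n}d\theta^2$, which absorbs the weight.

**(T3)** [W1]. The relation "$V$ bounds $K$" passes to limits of stationary integral varifolds.

**(T4)** [W2]. If a $C^2$ function restricted to the support of a stationary $n$-varifold has a local maximum at $p$, then the $n$ smallest eigenvalues of its Hessian at $p$ have nonpositive sum.

**(T5)** Bounded entire solutions of $\Delta v+2v(1-v^2)=0$ satisfy $|\nabla v|\le1-v^2$ [M]. Two-sided stable minimal surfaces in a three-manifold satisfy the local estimate $|A|\le C/\operatorname{dist}(\cdot,\partial)$ [Sc]. Closed embedded minimal hypersurfaces of round spheres are connected (Frankel).

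## 3. Monotone minimal hypersurfaces

For $\Lambda<2|\mathbb S^n|$, let $\mathcal M_\Lambda$ be the set of pairs $(V,K)$ such that $K$ is increasing and $V$ is a $G$-invariant stationary integral varifold in $\mathbb S^{n+1}$, of mass at most $\Lambda$, that bounds $K$. We allow $V=0$. Write $M=\operatorname{spt}V$.

**Lemma 2.** *Let $(V,K)\in\mathcal M_\Lambda$. Then $M$ is smooth with multiplicity one away from $\pm\mathbf e_1,\pm\mathbf e_2$. It meets the edge orthogonally, at finitely many values $s\in(0,\pi)$, which we call its zeros. There is $d=d(\Lambda)\in(0,1)$ such that the zeros are at distance at least $2d$ from each other and from $0,\pi$.*

*Proof.* By the monotonicity formula, all densities of $V$ and of its tangent cones are less than $2$. By (T3), a tangent cone $T$ at $p$ bounds a blow-up $K_p$ of $K$. By Allard's theorem, $p$ is regular if $T$ is a hyperplane.

If $w'(p)\ne0$, then $T$ is $\mathbb R^{n-2}$ times a cone over a geodesic net in $\mathbb S^2$. The vertex degrees are even and less than $4$, so $T$ is a hyperplane. This step does not use that $K$ is increasing.

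If $w'(p)=0$, then $T\subset\mathbb R^2\times\mathbb R^{n-1}$ is $O(n-1)$-invariant, and it is smooth off $\mathbb R^2\times0$ by the same argument. A tangent cone of $T$ at a nonzero point of $\mathbb R^2\times0$ is a line times a cone over minimal latitude spheres, hence a hyperplane. So the link of $T$ is smooth and connected.

Suppose in addition that $x_i(p)\neq0$ and $p\ne\pm\mathbf e_i$ for some $i$. Then $K_p$ is mapped into itself by translations in a direction $v\neq0$, the projection of $\pm\mathbf e_i$. Thus $\nu\cdot v$ has a sign on the link, where it satisfies $\Delta(\nu\cdot v)=-|A|^2\nu\cdot v$. Either $A\equiv0$, or $\nu\cdot v\equiv0$ and $T$ splits off a line. In both cases $T$ is a hyperplane.

Suppose instead that $w'(p)=0$ and $x(p)=0$. The link modulo $O(n-1)$ is a connected curve in a hemisphere, invariant under both reflections. Since $K_p$ is increasing, $\mathbf e_1$ lies in its closure and $\mathbf e_2$ in the closure of its complement. So the curve meets the boundary circle and is an arc. The product of the two reflections fixes a point of this arc, which must be the centre. There the arc is tangent to a mirror, so one reflection exchanges its sides. This contradicts the invariance of $K_p$, so such $p$ are not in $M$.

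At an edge point of $M$, both reflections fix the normal pointing into $K$, so this normal is $\pm\partial_s$. Finally, $\mathcal M_\Lambda$ is compact by (T3), and convergence is smooth near the edge by Allard's theorem. This gives $d$. ∎

**Lemma 3.** *If $M$ has $N\ge3$ zeros, then $M$ is smooth and diffeomorphic to $\#_{N-1}(S^1\times S^{n-1})$.*

*Proof.* Each component of $M'=M\setminus\{\pm\mathbf e_1,\pm\mathbf e_2\}$ is stationary in the sphere, so it has volume at least $|\mathbb S^n|$. Hence $M'$ is connected. Let $\nu\in\mathbb R^{n+2}$ be the unit normal pointing into $K$, and let $\nu_i=\nu\cdot\mathbf e_i$. Then $\Delta\nu_i=-|A|^2\nu_i$, and $\nu_1\ge0$ where $x_1>0$.

If $\nu_1$ vanishes at a point with $x_1>0$, then $\nu_1\equiv0$ by the strong maximum principle and analyticity. Then $M$ is the suspension of a minimal hypersurface of $\mathbb S^n$. That hypersurface is smooth, because $M$ has only isolated singularities. Its quotient by $O(n-1)$ is an arc or a circle, on which $x_2\mapsto-x_2$ has exactly $N$ fixed points. This forces $N\le2$.

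So $\nu_1>0$ where $x_1>0$, and likewise $\nu_2<0$ where $x_2>0$. Suppose $\mathbf e_1\in M$. Points have zero capacity, so the positive superharmonic function $\nu_1$ has a positive lower bound near $\mathbf e_1$. But $\nu_1(p)=\nu\cdot(\mathbf e_1-p)\to0$ as $p\to\mathbf e_1$, a contradiction. The same holds at $\mathbf e_2$. Thus $M$ is smooth, $\mathbf e_1$ is interior to $K$, and $\mathbf e_2$ is interior to its complement.

The quotient $\Sigma=M/O(n-1)$ is a compact connected surface, properly embedded in a three-ball and hence orientable. On the quadrant $z_1,z_2\ge0$ put
$$\alpha=(z_1+z_2)/\sqrt2,\qquad b=(z_2-z_1)/\sqrt2. \tag{2}$$
By the signs of $\nu_1,\nu_2$, each segment with $s$ and $\alpha$ fixed meets $\Sigma$ at most once. It does so exactly when $\alpha\ge\alpha_0(s)$, where $\alpha_0(s)$ marks the unique point of $\Sigma$ on the two axes of the quadrant. The function $\alpha_0$ is continuous and vanishes exactly at the zeros. The signs also show that $M$ crosses each quarter of $\mathcal C$ exactly once.

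So each quarter of $\Sigma$ is the one-point compactification of $\{\alpha\ge\alpha_0(s)\}$. This is a disc with $N+1$ sides on the mirrors and one side on $\partial\Sigma$. Counting vertices, edges and faces,
$$\chi(\Sigma)=(N+4)-(2N+6)+4=2-N.$$
The coordinates $w'$ trivialize the normal bundle of $M\cap\{w'=0\}$ in $M$. Hence
$$M\cong(\Sigma\times S^{n-2})\cup(\partial\Sigma\times D^{n-1})=\partial(\Sigma\times D^{n-1}).$$
This is the boundary of an orientable $(n+1)$-dimensional handlebody with $N-1$ one-handles. ∎

Fix $N\ge3$. It remains to find an element of some $\mathcal M_\Lambda$ with exactly $N$ zeros.

## 4. Pins and the flipping family

Let $\Delta$ be the simplex $0=t_0\le t_1\le\dots\le t_N\le t_{N+1}=\pi$, and put $\ell_i=t_{i+1}-t_i$. Let $\sigma_t=(-1)^i$ on $(t_i,t_{i+1})$, extended to be even and $2\pi$-periodic. A *jump* of $\sigma_t$ is a point of $(0,\pi)$ where it actually changes sign. For small $\delta>0$ put
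$$\vartheta(r)=\delta^{-2}(\delta-|r|)_+,\qquad a=\vartheta*\sigma_t,\qquad P^\pm=\{s:\pm a(s)>3/4\}.$$
Two translates of $\vartheta$ at distance at most $\delta$ differ by at most $3/2$ in $L^1$. Therefore
$$|s^+-s^-|>\delta\quad\text{whenever }s^\pm\in P^\pm. \tag{3}$$

Let $\psi(a)=16(a-\frac34)_+^2$. Fix a smooth even cutoff $\chi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $|u|\le1$ define
$$p^+=\frac5\varepsilon\chi(z_2/\varepsilon)(1-\varepsilon-u)_+^2,\qquad p^-=\frac5\varepsilon\chi(z_1/\varepsilon)(1-\varepsilon+u)_+^2,$$
$$J(t,u)=\int_Y\big(e_\varepsilon(u)+\psi(a)p^++\psi(-a)p^-\big)\,dm.$$
The last two terms are the *pins*. They push $u$ towards $\pm1$ on the part of $H^\pm$ over $P^\pm$. The Euler–Lagrange equation in $u$ is
$$\varepsilon^2Lu+2u(1-u^2)+q^+-q^-=0, \tag{4}$$
where
$$q^+=10\,\psi(a)\chi(z_2/\varepsilon)(1-\varepsilon-u)_+,\qquad q^-=10\,\psi(-a)\chi(z_1/\varepsilon)(1-\varepsilon+u)_+.$$
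Its solutions with $|u|\le 1$ satisfy $|\nabla u|\le C/\varepsilon$.

Let $\gamma^\pm(s)\,ds$ be the push-forward of $p^\pm dm$ under $s$. Then $0\le\gamma^\pm\le C\sin^{n-2}s$. We say that *a $\pm$ pin is active at $s$* if $s\in P^\pm$ and $\gamma^\pm(s)>0$. Define the *forces*
$$F^\pm(\tau)=2\int_0^\pi\tilde\vartheta(s,\tau)\,\psi'(\pm a(s))\,\gamma^\pm(s)\,ds,$$
where $\tilde\vartheta(s,\tau)=\vartheta(s-\tau)+\vartheta(s+\tau)+\vartheta(2\pi-s-\tau)$. Then $0\le F^\pm\le C$, and $F^\pm(\tau)>0$ exactly when a $\pm$ pin is active at some $s$ with $|s-\tau|<\delta$. Differentiating the convolution gives
$$\partial_{t_i}J=(-1)^{i-1}(F^+-F^-)(t_i),\qquad |a'(s)|\le2\sum_{\text{jumps }\tau}\tilde\vartheta(s,\tau). \tag{5}$$

**Lemma 4 (the flipping family).** *There is $\Lambda<2|\mathbb S^n|$ with the following property. For all small $\delta$, and all $\varepsilon$ small in terms of $\delta$, there is a continuous family $\{u_t\}_{t\in\Delta}$ of increasing Lipschitz functions with $|u_t|\le1$ and $\max_\Delta J(t,u_t)<\Lambda$.*

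*Proof.* Let $f=\eta\prod_{i=1}^N(\cos s-\cos t_i)$, whose sign is $\sigma_t$, and set
$$u_t=\tanh\frac{f+(|z_1|-|z_2|)/\sqrt2}{\varepsilon}.$$
In the coordinates (2) the quadrant is $\{\alpha\ge|b|\}$, and $u_t=\tanh((f-b)/\varepsilon)$ there. Also $|\nabla(f-b)|^2=1+b^2+|\nabla f|^2$ and $\rho^2\le(1+\alpha^2)^{-1}$. Hence, uniformly in $t$,
$$\limsup_{\varepsilon\to0}\int e_\varepsilon(u_t)\,dm\le4\int_{\mathbb S^{n-1}}\Big(1+\frac{f^2+|\nabla f|^2}2\Big)\int_{|f|}^\infty\frac{d\alpha}{(1+\alpha^2)^{(n+1)/2}}\,d\omega.$$
The right side equals $2|\mathbb S^n|-4\int|f|+O(\eta^2)$. By compactness of $\Delta$ we have $\int|f|\ge c\eta$. Fix $\eta$ small enough that the right side is uniformly below $2|\mathbb S^n|$.

For small $\varepsilon$, the pin terms vanish wherever $s$ is at distance at least $\delta$ from every $t_i$. So they contribute at most $CN\delta$. ∎

Fix this $\Lambda$, and let $d=d(\Lambda)$.

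**Lemma 5.** *For $\delta,\varepsilon$ as in Lemma 4 and all small $\kappa>0$, the functional*
$$J_\kappa=J+\kappa\sum_{i=0}^N\sqrt{\ell_i}$$
*has a critical point $(t,u)$ with all $\ell_i>0$, with $u$ increasing and $|u|\le1$, and with $J\le\Lambda$.*

*Proof.* Run the negative gradient flow of $J_\kappa$, using $L^2(m)$ for $u$ and the Euclidean metric on $\{\sum\ell_i=\pi\}$. While the $\ell_i$ stay positive, this is a semilinear heat equation coupled to an ODE, with locally Lipschitz nonlinearities. So it is well posed and depends continuously on the data.

The flow preserves $|u|\le1$. It also preserves increasing functions. To see this, note that for fixed $u$ the term $q^+-q^-$ is increasing. Differentiate the equation in $z_i$ using (1), and apply the maximum principle for bounded functions on $\{z_i>0\}$.

Let $\Delta_r=\{\min\ell_i\ge r\}$. The $t$-gradient of $J$ is bounded, and some $\ell_i$ is at least $\pi/(N+1)$. So for small $r$, every $\ell_i$ that equals $r$ at a point of $\partial\Delta_r$ has negative velocity.

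Start the flow at $(t,u_t)$ for $t\in\Delta_r$. If every trajectory left $\Delta_r$, the exit point would define a continuous retraction $\Delta_r\to\partial\Delta_r$, which is impossible (Ważewski's principle). So some trajectory stays in $\Delta_r$ forever. Its velocity tends to zero along a sequence of times, and parabolic estimates give a limit with the stated properties. ∎

Call $(t,u)$ *balanced* if $t\in\Delta$, $u$ is an increasing solution of (4) with $|u|\le1$, $J(t,u)\le\Lambda$, and
$$F^+(\tau)=F^-(\tau)\quad\text{at every jump $\tau$ of }\sigma_t.$$
The critical points of Lemma 5 satisfy
$$(-1)^{i-1}(F^+-F^-)(t_i)=\tfrac\kappa2\big(\ell_i^{-1/2}-\ell_{i-1}^{-1/2}\big). \tag{6}$$
As $\kappa\to0$ with $\delta,\varepsilon$ fixed, they converge in $C^1_{\rm loc}$ to a balanced pair. Indeed, sum (6) over the odd number of $t_i$ that tend to a given jump. The right side telescopes to $O(\kappa)$.

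## 5. Balanced pairs converge to minimal hypersurfaces

For $(V,K)\in\mathcal M_\Lambda$, let $\sigma_K(s)$ be $+1$ or $-1$ according as the edge point $(0,s)$ is interior to $K$ or to its complement.

We first record a consequence of (T2).

**(S)** *Take increasing solutions of (4) with bounded energy and $\varepsilon\to0$. Off the mirrors and off $\{w'=0\}$, the support of the limit varifold is a smooth minimal hypersurface. It is either stable or contained in the equator $S_0=\{w_1=0\}$.*

Indeed, rotation of $z$ preserves $g$ and $m$. So $z_2\partial_1u-z_1\partial_2u$ is a nonnegative solution of the linearized equation on $\{z_1,z_2>2\varepsilon\}$. If it is positive, then $u$ is stable there, and (T2) applies. The singular set in (T2) is too small to contain an orbit with $w'\ne0$. If it vanishes identically, then $u$ depends only on $s$ there, and $S_0$ is the only minimal level set of $s$.

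**Proposition 6.** *Let $(t^j,u_j)$ be balanced, with $\delta_j\to0$ and $\varepsilon_j/\delta_j\to0$. Then there is $(V,K)\in\mathcal M_\Lambda$ such that $e_{\varepsilon_j}(u_j)\,m\to\|V\|$ on $Y$, and $u_j\to2\cdot1_K-1$ and $\sigma_{t^j}\to\sigma_K$ in $L^1$.*

*Proof.* We drop the index $j$. Let $t\to t^\infty$, $e_\varepsilon m\to\mu$, and $\varepsilon\nabla u\otimes\nabla u\,m\to Q$. The energy bound gives $u\to2\cdot1_K-1$ for an increasing set $K$.

**Step 1: the pins at scale $\varepsilon$.** Let $B$ be the set where $s$ is within $2\delta$ of a jump and $\min(|z_1|,|z_2|)\le\varepsilon\delta^{-1/2}$. It has measure $O(\varepsilon\sqrt\delta)$, so it contributes $O(\sqrt\delta)$ to the integral of any function bounded by $C/\varepsilon$.

Blow up at scale $\varepsilon$ about points outside $B$ that stay in a compact set. The limit $v$ either solves $\Delta v+2v(1-v^2)=0$ or, up to exchanging signs, solves
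$$\Delta v+2v(1-v^2)+10\chi(y)(1-v)=0.$$
Here $y$ is a Euclidean coordinate, and $v$ is even in $y$ and nonincreasing in $|y|$.

We claim that $v\equiv1$ in the second case. Let $h(y)\in[0,2]$ be the supremum of $1-v$ over the other variables. It is Lipschitz, even, and nondecreasing for $y\geq 0$. As a supremum of subsolutions, it satisfies weakly
$$h''\ge10\chi h+2h(1-h)(2-h).$$
Thus $(h')^2-h^2(2-h)^2$ is nondecreasing for $y>0$. Since $h$ is bounded, this quantity is nonpositive, so $h'\le2h$. On $[-1,1]$ we have $h''\ge9h$, which gives $h'(1^-)\ge3\tanh(3)\,h(1)$. As $3\tanh3>2$, we get $h(1)=0$, and then $h\equiv0$.

Two things follow. First, $u\to\pm1$ locally uniformly on the part of $H^\pm$ over each interval $(t_i^\infty,t_{i+1}^\infty)$ of sign $\pm$. Second,
$$\varepsilon^{-1}\psi(a)\,1_{\{|z_2|\le2\varepsilon\}}(1-\varepsilon-u)_+^2\to0\quad\text{in }L^1_{\rm loc}, \tag{7}$$
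and likewise for the other sign.

We also have
$$\operatorname{tr}Q\le\mu. \tag{8}$$
Indeed, by (T5), $\varepsilon|\nabla u|^2\le(1+o(1))e_\varepsilon$ locally on $\{|u|\le1-\eta\}\setminus B$. For the remaining region, test (4) with $\Phi(u)$, where $\Phi$ is piecewise linear, vanishes on $[-1,0]$ and at $1$, and has $\Phi(1-\eta)=-\eta$. Since $\int q^-dm\le C\varepsilon$, this gives $\int_{\{u>1-\eta\}}\varepsilon|\nabla u|^2dm\le C\eta$. The same holds for $-u$. Letting $\eta\to0$ proves (8).

**Step 2: the limit varifold.** Let $X$ be a $G$-invariant vector field with compact support in $Y$. Multiply (4) by $X\cdot\nabla u$ and integrate. Since $|X^{z_i}|\le C|z_i|$, (7) removes all pin terms except those containing $a'$. By (5),
$$\Big|\int\operatorname{div}_mX\,d\mu-\int\nabla X:dQ\Big|\le\limsup\sum_{\text{jumps }\tau}(F^++F^-)(\tau)\sup_{|s-\tau|\le\delta}|X^s|. \tag{9}$$
Take $X=\zeta\,z_2\chi(z_2/r)\partial_{z_2}$, with $\zeta$ an invariant test function, and let $r\to0$. This gives $Q(\nu,\nu)=\mu$ on $H^+$, where $\nu$ is the normal of $H^+$. With (8), it follows that $Q=\nu\otimes\nu\,\mu$ on $H^+$. The same holds on $H^-$, and so $\mu$ vanishes on the edge.

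Off the mirrors (T1) applies. So $\mu$ is the weight of a varifold $V$ on $Y$, not yet known to be integral on the mirrors, and the left side of (9) is $|\delta V(X)|$.

**Step 3: the forces.** Let jumps $\tau$ converge to $\tau_0$. If $\tau_0\in\{0,\pi\}$, then $F^\pm(\tau)\to0$ because $\gamma^\pm\le C\sin^{n-2}s$.

Otherwise, suppose that there are points $(z,\tau_0)\notin\operatorname{spt}V$ off the mirrors with $|z|$ arbitrarily small. Near such a point we have, say, $u>1-\varepsilon$. Since $u$ is increasing, $\gamma^+\le C|z|$ near $\tau_0$. Balance then gives $F^-(\tau)=F^+(\tau)\le C|z|$. So again the forces tend to zero.

If there are no such points, then $\operatorname{spt}V$ contains an open piece of $\{s=\tau_0\}$. By (S) and unique continuation, $\tau_0=\pi/2$ and $V\ge|S_0|$. Call this the *exceptional case*.

In the non-exceptional case put $\tilde V=V$. In the exceptional case put $V^\circ=V-|S_0|$ and $\tilde V=V^\circ+R_\#V^\circ$, where $R$ is the reflection in $S_0$. Fields invariant under $R$ are tangent to $S_0$. So in both cases (9) and averaging show that $\tilde V$ is stationary in $Y$. Its mass is at most $\Lambda$.

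Any stationary varifold of finite mass in $Y$ is stationary in $\mathbb S^{n+1}$. To see this, note that the round gradient of $\rho$ has divergence at least $(n-2)/\rho-n$ along every $n$-plane. Testing with this field times a nondecreasing cutoff of $\rho$ shows that $1/\rho$ is integrable. Hence cutoffs near $\mathcal C$ cause no error in the limit.

By the monotonicity formula, $\tilde V$ has density less than $2$ everywhere, and $\mu\ll\mathcal H^n$.

**Step 4: integrality.** Let $I=(t_i^\infty,t_{i+1}^\infty)$ have sign $+$. Let $U^\pm$ be the open sets off the mirrors on which $u\to\pm1$ locally uniformly. Let $Z$ consist of the points $(z_1,0,s)$ with $z_1\ne0$ and $s\in I$ whose half-line $\{z_2>0\}$ misses $U^+$.

Almost every such half-line contains points of $U^-$ arbitrarily near $H^+$. By Step 1, $u\to1$ at its endpoint. So $u$ makes a full transition on each side of $H^+$. Since $e_\varepsilon\ge(1-u^2)|\partial_2u|$, Fatou's lemma gives $\mu\ge2\mathcal H^n\llcorner Z$. The density bound forces $\mathcal H^n(Z)=0$.

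Near any other point $(z_1,0,s)$ with $z_1\ne0$ and $s\in I$, we have $u>1-\varepsilon$ because $u$ is increasing, so $\mu$ vanishes there. Hence $\mu$ vanishes on the part of $H^+$ over $I$. The same argument applies to intervals of sign $-$.

Apart from an $\mathcal H^n$-null set, every remaining point has a neighbourhood free of pins, where (T1) applies. Therefore $V$ is integral and bounds $K$. In the non-exceptional case, $(V,K)\in\mathcal M_\Lambda$.

**Step 5: the exceptional case.** Now $\tilde V$ is integral, has density less than $2$, and bounds a $G$-invariant set. By the proof of Lemma 2, it is smooth where $w'\ne0$. The density bound shows that $V$ has multiplicity one on $S_0$. So by (S), $\operatorname{spt}\tilde V$ meets $S_0\cap Y$ only within the mirrors.

At such a meeting point, $R$-invariance makes $\operatorname{spt}\tilde V$ orthogonal to $S_0$. Their intersection is then an $(n-1)$-manifold inside the mirrors, so $\operatorname{spt}\tilde V$ is tangent to a mirror somewhere. By symmetry it coincides with that mirror nearby. This is impossible for a multiplicity-one boundary of a $G$-invariant set.

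So $\operatorname{spt}V^\circ$ misses $S_0\cap Y$, and each of $V^\circ\llcorner\{\pm w_1>0\}$ is stationary. The function $w_1$ has integral zero on every stationary varifold, so $V^\circ=0$. Thus $V=|S_0|$, and again $(V,K)\in\mathcal M_\Lambda$.

Finally, $\sigma_K=+1$ almost everywhere on $I$, since otherwise $Z$ would contain an open subset of $H^+$. The same holds for the other sign, so $\sigma_{t^\infty}=\sigma_K$. ∎

## 6. Structure at scale $\delta$

Proposition 6 still allows several $t_i$ to merge. To exclude this, we need to locate the transitions of $u$ on the edge to within a fraction of $\delta$.

**Proposition 7.** *Let $\beta>0$. If $\delta$ is small, and $\varepsilon$ is small in terms of $\delta$, then for each balanced $(t,u)$ there is a step function $\sigma_*:[0,\pi]\to\{\pm1\}$ such that:*

1. *its number of jumps is the number of zeros of some element of $\mathcal M_\Lambda$, and its jumps are at distance at least $d$ from each other and from $0,\pi$;*
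2. *$\|\sigma_t-\sigma_*\|_{L^1[0,\pi]}<\beta$;*
3. *$\sigma_*(s)u(z,s)>1-\varepsilon$ whenever $|z_1|,|z_2|\le2\varepsilon$ and $s$ is at distance at least $\delta/4$ from the jumps of $\sigma_*$.*

*Proof.* Suppose not. Then there are $\delta_i\to0$ and, for each $i$, a sequence of counterexamples with $\varepsilon\to0$. For fixed $i$, take local Hausdorff limits as $\varepsilon\to0$:
$$K_i^\pm=\lim\big(\{\pm u\ge-1+\varepsilon\}\cup(H^\pm\cap\{s\in P^\pm\})\big),\qquad A_i^\pm=\lim\{q^\pm>0\}\subset H^\pm.$$
The closed sets $K_i^\pm$ cover $Y$. The set $K_i^+$ is increasing and $K_i^-$ is decreasing. Put $\Gamma_i=K_i^+\cap K_i^-$.

Off $A_i^+\cup A_i^-$, (T1) shows that $\Gamma_i$ is the support of a stationary integral varifold, whose weight is the limit energy measure $\mu_i$. Here we use that $q^\pm>0$ at any point of $H^\pm$ over $P^\pm$ where $u$ is near $\mp1$.

Apply Proposition 6 to a diagonal sequence. This gives $(V,K)\in\mathcal M_\Lambda$ with $\mu_i\to\|V\|$, and the phases and sign functions converge as well. Let $M=\operatorname{spt}V$.

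**Step 1: active pins are never extreme in $s$.** Write $\delta=\delta_i$. We claim:

> **(E)** If $(z,s)\in A_i^\pm$ and $s\ge3\delta$, then $(z,s')\in K_i^\pm$ for some $s'\in[s-2\delta,s)$. If $s\le\pi-3\delta$, the same holds for some $s'\in(s,s+2\delta]$.

By symmetry it suffices to prove the first statement for the sign $-$. Since $z_1=0$ and $K_i^-$ is decreasing, it is enough to find an edge point $(0,s')\in K_i^-$ with $s'\in[s-2\delta,s)$. Suppose there is none.

Along the sequence $\varepsilon\to0$, a $-$ pin is active at points $s_\varepsilon\to s$. Also $P^-$ eventually misses each compact subset of $[s-2\delta,s)$. So there are $r_\varepsilon\to s$ with $a(r_\varepsilon)\to-3/4$ and
$$0>a'(r_\varepsilon)=\delta^{-2}\Big(\int_{r_\varepsilon}^{r_\varepsilon+\delta}\sigma_t-\int_{r_\varepsilon-\delta}^{r_\varepsilon}\sigma_t\Big).$$
The value of $a$ shows that $\{\sigma_t=1\}$ has measure at least $\delta/8-o(1)$ in $(r_\varepsilon-\delta,r_\varepsilon+\delta)$. The sign of $a'$ puts at least half of this measure to the left of $r_\varepsilon$. So $\sigma_t$ takes the value $1$ in $(s_\varepsilon-\delta,s_\varepsilon)$. It also takes the value $-1$ there, because $a(s_\varepsilon)<0$.

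This interval therefore contains a jump $\tau$, and $F^-(\tau)>0$. By balance, a $+$ pin is active within $\delta$ of $\tau$. By (3), it lies in $(s_\varepsilon-2\delta,s_\varepsilon-\delta)$. On that slice, $u<1-\varepsilon$ at a point with $|z_2|\le2\varepsilon$, and we may take $z_1=0$ because $u$ is increasing. In the limit this gives an edge point of $K_i^-$ over $[s-2\delta,s-\delta]$, a contradiction.

**Step 2: all limit points of $\Gamma_i$ lie in $M$.** Let $p\in Y\setminus M$, say $p\in\operatorname{int}K$. We show that $p$ is not a limit of points of $K_i^-$. Let $\mathcal L$ be the part of the mirrors over the values $t^\infty_1,\dots,t^\infty_N$ from Proposition 6.

Suppose first that $p\notin\mathcal L$. If there are no pins near $p$, the claim follows from the lower density bound, from $\mu_i\to\|V\|$, and from convergence of the phases. Otherwise $p\in H^+$, because $\sigma_{t^\infty}=\sigma_K$. In that case increase $|z_2|$ slightly, apply the previous case, and use that $K_i^-$ is decreasing.

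Now suppose that $p\in\mathcal L$ is such a limit. After increasing $|z_2|$ slightly we may assume $z_2(p)\neq0$, and then $z_1(p)=0$. Near $p$, all limit points of $K_i^-$ lie in $\{z_1=0,\ s=s(p)\}$. Hence
$$f=(s-s(p))^2+z_1^2-\eta\,(z_2-z_2(p))^2$$
has local maxima on $K_i^-$ at points $p_i\to p$.

Since $f$ is strictly convex in $s$, we have $p_i\in\Gamma_i$, and (E) gives $p_i\notin A_i^-$. If $s(p)\in\{0,\pi\}$, then $f$ is monotone in $s$ and one half of (E) suffices. Also $p_i\notin A_i^+$, since $z_2(p_i)\ne0$. But for small $\eta$, the $n$ smallest eigenvalues of the Hessian of $f$ have positive sum near $p$. This contradicts (T4).

**Step 3: sub- and supersolutions.** Fix a zero $s_0$ of $M$, say with $K$ on the side of smaller $s$. In a small box about $(0,s_0)$, $M$ is a graph $s=\varphi(z)$ with $D\varphi(0)=0$. In this box define
$$\varphi_i^+(z)=\max\{s:(z,s)\in K_i^+\},\qquad\varphi_i^-(z)=\min\{s:(z,s)\in K_i^-\}.$$
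Then $\varphi_i^-\le\varphi_i^+$. The set $\Gamma_i$ contains both graphs and lies between them. By Step 2, both functions converge uniformly to $\varphi$.

We claim that, for large $i$, $\varphi_i^+$ is a viscosity subsolution of the equation for invariant minimal graphs. By (E), its graph avoids $A_i^+$. So at a contact point with $z_1\ne0$, the required inequality follows from (T4).

Suppose a smooth function $h$ touches $\varphi_i^+$ strictly from above at a point with $z_1=0$. For small $\eta>0$, the function $\varphi_i^+-h+\eta|z_1|$ has a local maximum nearby. This maximum has $z_1\ne0$, because $\varphi_i^+$ is nondecreasing in $|z_1|$. Apply the previous case and let $\eta\to0$. This proves the claim. Likewise $\varphi_i^-$ is a supersolution.

**Step 4: $\varphi_i^+(0)=\varphi_i^-(0)$ for large $i$.** We use improvement of flatness, in the style of [Sa]. Put
$$\operatorname{osc}(r)=\sup_{|z|\le r}\varphi_i^+-\inf_{|z|\le r}\varphi_i^-.$$
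Choose $\theta\in(0,\frac14)$ so that every harmonic function on the unit disc that is even in both variables and has values in $[0,1]$ oscillates by less than $\theta/2$ on $\{|z|\le\theta\}$. This is possible because its gradient vanishes at $0$.

Let $\eta$ be small, and choose $r_0\le\eta^2$ so small that $\operatorname{osc}(r_0)\le\eta r_0$ for large $i$. Put $r_l=\theta^lr_0$. We show by induction that $\operatorname{osc}(r_l)\le\eta r_l$ for all $l$.

Assume this up to index $l$. Off the mirrors, (S) and (T5) bound the curvature of the surface $\Gamma_i/O(n-1)$ by $C/\min(|z_1|,|z_2|)$. For small $\eta$, the induction hypothesis therefore makes it a union of graphs of small slope near the diagonal segment $\{z_1=z_2>0,\ r_l/2\le|z|\le r_0/2\}$. The number of sheets is constant along this segment. It is one at the outer end for large $i$, by Allard's theorem.

Suppose the induction step fails along a sequence $\eta\to0$. Rescale to
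$$v^\pm(z)=\frac{\varphi_i^\pm(r_lz)-\inf_{|z|\le r_l}\varphi_i^-}{\eta r_l}\in[0,1].$$
The lower-order terms of the rescaled equation tend to zero, because $r_l\le\eta^2$. So the upper relaxed limit $\overline v$ of $v^+$ is subharmonic, the lower relaxed limit $\underline v$ of $v^-$ is superharmonic, and $\underline v\le\overline v$.

On compact subsets of the open quadrants, the curvature bound and the sheet count show that $\Gamma_i$ is eventually a single minimal graph. Interior estimates give $\overline v=\underline v$ there. The axes have measure zero, so the mean value inequalities give $\overline v\le\underline v$ everywhere.

Thus $v^\pm$ converge locally uniformly to one harmonic function, even in both variables. This contradicts the choice of $\theta$ and completes the induction. In particular $\varphi_i^+(0)=\varphi_i^-(0)$.

**Conclusion.** By Steps 2 and 4, for large $i$ the set $\Gamma_i$ meets the edge in exactly one value of $s$ near each zero of $M$, and nowhere else. Let $\sigma_*$ jump at these values, with the same sequence of signs as $\sigma_K$. Then (1)–(3) hold for the $i$-th sequence once $\varepsilon$ is small. This is a contradiction. ∎

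## 7. Proof of Theorem 1

Put $\lambda=d/(10N)$ and $\beta=\lambda/10$. Choose $\delta<\beta$ and $\varepsilon$ as in Lemma 4 and Proposition 7. As $\kappa\to0$, the critical points of Lemma 5 converge to a balanced pair. Let $\sigma_*$ be the function that Proposition 7 assigns to this pair. Conditions (2) and (3) of that proposition are open, so they hold for a critical point $(t,u)$ of $J_\kappa$ with small $\kappa>0$.

We record two facts about $(t,u)$.

* **(a)** If a $\pm$ pin is active at $s$, then $s$ is within $\delta/4$ of $\{\sigma_*=\mp1\}$. This follows from Proposition 7(3), because $u$ is increasing.
* **(b)** If two adjacent intervals of $t$ have different lengths, then a pin with the sign of the longer one is active within $\delta$ of their common endpoint. This follows from (6).

Call an interval $(t_i,t_{i+1})$ *long* if $\ell_i>\lambda$, and *short* otherwise. At least one is long. We claim that all are.

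If not, let $[p,q]$ be a maximal run of short intervals, so that $0<q-p\le d/10$. By symmetry, assume that a long interval of sign $+$ ends at $p$. By (b), a $+$ pin is active at some $s^+$ with $|s^+-p|<\delta$. By (a), $\sigma_*=-1$ somewhere within $2\delta$ of $p$. On the other hand, $\sigma_*=1$ on all of $(p-\lambda,p)$ except a set of measure less than $\beta$. So $\sigma_*$ jumps from $+1$ to $-1$ at a point $\zeta$ with $|\zeta-p|\le\lambda/5$.

Since $\zeta\le\pi-d$, we have $q<\pi$, so a long interval begins at $q$. It overlaps $(\zeta,\zeta+d)$ in length at least $4\lambda/5$, so its sign is $-$. By (b), a $-$ pin is active at some $s^-$ with $|s^--q|<\delta$.

By (a), $s^+\ge\zeta-\delta/4$ and $s^-\le\zeta+\delta/4$. The separation (3) then forces
$$p-\delta<s^-<s^+-\delta<p.$$
So $\sigma_t=1$ on $(s^--\delta,s^-)$, which gives $a(s^-)\ge0$. This contradicts $s^-\in P^-$.

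Hence all $N+1$ intervals are long. The functions $\sigma_t$ and $\sigma_*$ have all intervals of constancy longer than $\lambda$, and they differ by less than $\lambda/10$ in $L^1$. So they have the same number $N$ of jumps.

By Proposition 7(1), some element of $\mathcal M_\Lambda$ has exactly $N$ zeros. With $N=k+1$, Lemma 3 gives the hypersurface $M_k$, and $|M_k|\le\Lambda<2|\mathbb S^n|$.

Finally, Lemma 2 bounds the number of zeros on $\mathcal M_{\Lambda'}$ for every fixed $\Lambda'<2|\mathbb S^n|$. Therefore $|M_k|\to2|\mathbb S^n|$. ∎
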